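\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\newcommand{\bC}{\mathbb{C}}\newcommand{\bR}{\mathbb{R}}\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bG}{\mathbb{G}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\MA}{{\rm MA}}\newcommand{\Ric}{{\rm Ric}}\newcommand{\re}{{\rm Re}\,}
\newcommand{\vphi}{\varphi}\newcommand{\eps}{\varepsilon}\newcommand{\fe}{\mathfrak{e}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}\newtheorem{defn}[thm]{Definition}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\begin{document}
\title{K-polystable cones and complete Calabi--Yau metrics\\ on affine manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
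\maketitle

\begin{abstract}
Let $X$ be a smooth affine variety with trivial canonical bundle that degenerates at infinity to a K-polystable Fano cone. We prove that $X$ carries a complete Ricci-flat K\"ahler metric of Euclidean volume growth with this tangent cone at infinity. The cone may have arbitrary klt singularities. This gives the existence direction of the Yau--Tian--Donaldson correspondence for such metrics, and it extends the theorem of Tian--Yau to singular divisors at infinity. The proof needs no approximate solution. It combines an excess decay estimate, uniform near the cone, with a fixed point argument that controls the automorphisms of the cone.
\end{abstract}

\tableofcontents

\section{Introduction}

All varieties are complex. By the theorem of C.~Li \cite{Li22} and the finite generation theorem of Liu--Xu--Zhuang \cite{LXZ}, a Fano variety with arbitrary klt singularities has a K\"ahler--Einstein metric exactly when it is K-polystable. The same is true for Ricci-flat K\"ahler cone metrics on Fano cones (\cite{CS,Li21}, using \cite{HL,BLXZ}).

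These singular metrics are the models at infinity of smooth ones. The tangent cone at infinity of a complete Ricci-flat K\"ahler manifold of Euclidean volume growth is a Fano cone, and its singularities are often not isolated (see \cite{DS,Liu,SZ}). The converse problem asks whether every algebraic degeneration to a K-polystable cone comes from such a metric. It is the existence half of the Yau--Tian--Donaldson picture for complete Calabi--Yau manifolds discussed in \cite{SZ,Sun}. We solve it for smooth affine varieties.

\medskip\noindent{\bf Notation:}
\begin{enumerate}[(i)]
\item $X$ is a smooth affine variety of dimension $n\ge2$. It has a nowhere vanishing algebraic $n$-form $\Omega$, and $\mu_X=\sqrt{-1}^{\,n^2}\Omega\wedge\bar\Omega$.
\item $dd^c=\sqrt{-1}\partial\bar\partial$, $\MA(v)=(dd^cv)^n$ and $\Delta_\omega={\rm tr}_\omega dd^c$. The Euclidean K\"ahler form of $\bC^N$ is $\omega_0$.
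\end{enumerate}

\begin{defn}
A degree function on $X$ is a map $\deg:\cO(X)\setminus\{0\}\to[0,\infty)$ that vanishes exactly on the constants and satisfies
\[
\deg(fg)=\deg f+\deg g,\qquad \deg(f+g)\le\max\{\deg f,\deg g\}.
\]
It is K-polystable if the associated graded ring $R=\bigoplus_dR_d$ is finitely generated and $\cC={\rm Spec}\,R$, polarized by this grading, is a K-polystable Fano cone in the sense of \cite{CS,Li21}. In particular $\cC$ is then normal and klt.
\end{defn}

We will see that $\cC$ has a nowhere vanishing homogeneous $n$-form $\Omega_\cC$. We always rescale $\deg$ so that $\Omega_\cC$ has degree $n$. Let $\Sigma\subset\cC$ be the union of the singular locus and the vertex. Put $\cC^\circ=\cC\setminus\Sigma$, and let $\omega_\cC$ be the Ricci-flat K\"ahler cone metric.

\begin{thm}\label{main}
Let $\deg$ be a K-polystable degree function on $X$. Then there is a smooth strictly psh function $u$ on $X$ with $\MA(u)=\mu_X$ such that the Ricci-flat metric $\omega=dd^cu$ has the following properties.
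\begin{enumerate}[(1)]
\item $\omega$ is complete and has Euclidean volume growth.
\item Every tangent cone at infinity of $(X,\omega)$ is the metric completion of $(\cC^\circ,\omega_\cC)$.
\item For every nonzero $f\in\cO(X)$ and every $x_0\in X$,
\[
\deg f=\lim_{r\to\infty}\frac{\log\sup_{B_\omega(x_0,r)}|f|}{\log r}.
\]
\end{enumerate}
\end{thm}

When $\cC$ has an isolated singularity, existence is due to Tian--Yau \cite{TY} and Bando--Kobayashi \cite{BK} for cones over K\"ahler--Einstein manifolds, and to Conlon--Hein \cite{CH} in general. Cones with non-isolated singularities occur in the QALE spaces of Joyce \cite{Joy}, in the metrics on $\bC^n$ of Y.~Li \cite{YLi}, Conlon--Rochon \cite{CR} and Sz\'ekelyhidi \cite{Sze19}, and on symmetric spaces \cite{BD,Ngh24}. These constructions start from an approximate solution, built from a model of the metric transverse to the singular strata. To our knowledge no existence theorem was available for general $\cC$. Theorem \ref{main} uses no information about $\omega_\cC$ near $\Sigma$ except a bound on its potential.

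\begin{cor}\label{corTY}
Let $\bar X$ be a normal projective variety, and let $D$ be an ample prime Cartier divisor with $-K_{\bar X}\sim aD$ for an integer $a\ge2$. Assume that $\bar X\setminus D$ is smooth and that $D$ is a K-polystable $\bQ$-Fano variety. Then $\bar X\setminus D$ has a complete Ricci-flat K\"ahler metric whose tangent cone at infinity is the Calabi cone over $D$.
\end{cor}

\begin{cor}\label{corCn}
Let $V=\{f=0\}\subset\bC^{m}$, $m\ge3$, be a K-polystable Fano cone. Here $f$ is irreducible and weighted homogeneous, of degree greater than $1$ for the normalized weights. Then $\{f=1\}$ has a complete Ricci-flat K\"ahler metric with tangent cone $V$ at infinity, and $\bC^m$ has one with tangent cone $V\times\bC$.
\end{cor}

For example, $f=xy-z_1^{a_1}\cdots z_k^{a_k}$ with $\sum a_i\ge2$ is allowed. This cone is toric, so it has a Ricci-flat cone metric for the volume minimizing weights \cite{Ber}. All weights are then at least $1$, by the Lichnerowicz bound (see the proof of Proposition \ref{linear}), so $\deg f\ge2$.

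\begin{rem}
We prove existence only. The necessity of K-polystability is proved in \cite{SZ} under quadratic curvature decay, and we do not treat it in general. We also do not treat uniqueness, the rate of convergence to the cone, or nonzero K\"ahler classes on crepant resolutions.
\end{rem}

Here is an outline of the proof. On a very large domain of $X$ we take the complete K\"ahler--Einstein metric of Cheng--Yau. At the outermost scale its potential is close to a model on $\cC$, and we propagate this closeness inward one scale at a time. At each step we subtract a pluriharmonic function and twist the embedding of $X$ by a small automorphism of $\cC$. The accumulated twist might move $X$ away from $\cC$ before the innermost scale is reached. To prevent this, we regard all the twists as unknowns, counted from the inner end, and determine them by Brouwer's theorem. The twisted varieties then stay close to $\cC$, because $X$ approaches $\cC$ at a polynomial rate that dominates the growth of the twists.

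Several ingredients have precedents. Excess decay modulo automorphisms was used for uniqueness and regularity by Sz\'ekelyhidi \cite{Sze20} and Chiu--Sz\'ekelyhidi \cite{ChS}, and the inward iteration is in the spirit of Avellaneda--Lin \cite{AL}. The description of harmonic functions of growth at most two follows the pattern of Hein--Sun \cite{HS} and Chiu \cite{Chiu}. We prove it directly on $\cC$, without the RCD theory of singular K\"ahler--Einstein metrics \cite{GSS}. Auxiliary Monge--Amp\`ere equations are used as in \cite{GPT}, projections to $\bC^n$ as in \cite{GGZ}, and $L^2$ extension as in \cite{DK}.

\section{Preliminaries}

\subsection{The cone and its potential}

Choose $d_0$ such that $R$ is generated in degrees at most $d_0$. Lift a homogeneous basis of $\bigoplus_{0<d\le d_0}R_d$ to functions $z_1,\dots,z_N\in\cO(X)$, of degrees $w_1,\dots,w_N$. This embeds both $X$ and $\cC$ in $\bC^N$. Degrees of polynomials will always be weighted degrees. Every $f\in\cO(X)$ is represented by a polynomial of degree $\deg f$. Every homogeneous element of the ideal $I_\cC$ is the top part of an element of $I_X$. Put $\Lambda_t={\rm diag}(t^{w_l})$ and $\fe=\sum w_lz_l\partial_{z_l}$.

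The weights may be irrational. Choose a $\bQ$-linear map $\ell$ from their $\bQ$-span to $\bQ$ such that the $\ell(w_l)$ are positive integers and $\ell$ preserves the order of the finitely many degrees that occur below. Put $\Lambda'_\tau={\rm diag}(\tau^{\ell(w_l)})$. It preserves $\cC$, and it commutes with every linear map that commutes with all $\Lambda_t$. Let $\cX\subset\bC^N\times\bC$ be the closure of $\{(\Lambda'_\tau x,\tau):x\in X,\ \tau\ne0\}$. Its fibre over $0$ is an $n$-dimensional subscheme of $\cC$, so it equals $\cC$. Hence $\cX$ is normal.

Since $\cC={\rm div}(\tau)$ is a prime divisor, there is an integer $n'$ such that $\tau^{n'}(\Lambda'_\tau)_*\Omega$ extends to a nowhere vanishing relative $n$-form along $\cC^\circ$. Call its restriction $\Omega_\cC$, and let $\mu_\cC$ be the corresponding measure. The units of $R$ are constant, so $\Omega_\cC$ is homogeneous and is independent of $\ell$ up to a scalar.

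For a multi-index $I$ of length $n$, put $w_I=\sum_{l\in I}w_l$. The quotient of $dz_I$ by the relative form is regular on $\cX$. Its order of vanishing along $\cC$ is $\ell(w_I-n)-\ell(\deg(dz_I/\Omega))$. Therefore
\begin{equation}\label{JI}
dz_I/\Omega=J_I+(\text{terms of degree}<w_I-n)\quad\text{on }X,
\end{equation}
where $J_I$ is homogeneous of degree $w_I-n$ and restricts to $dz_I/\Omega_\cC$ on $\cC$.

K-polystability enters only through the following result.

\begin{thm}[\cite{Li21}; see also \cite{CS,Ngh23}]\label{cone}
There is a psh function $\vphi$ on $\cC$, comparable to $\sum|z_l|^{2/w_l}$, that is smooth and strictly psh on $\cC^\circ$ and satisfies there
\[
\fe\vphi=\bar\fe\vphi=\vphi,\qquad \MA(\vphi)=\mu_\cC.
\]
\end{thm}

Thus $\omega_\cC=dd^c\vphi$, the $(1,0)$-gradient of $\vphi$ is $\fe$, and $|\partial\vphi|^2=\vphi$. It follows that $\log\vphi$ is psh. So $F(\vphi)$ is psh whenever $F(e^s)$ is convex and increasing in $s$.

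\subsection{Varieties close to the cone}

Let $\bG$ be the group of $g\in{\rm GL}_N$ that commute with all $\Lambda_t$ and preserve $\cC$ and $\mu_\cC$. For such $g$ we have $g_*\Omega_\cC=\chi(g)\Omega_\cC$ with $|\chi(g)|=1$. Put $|g|=\max\{\|g\|,\|g^{-1}\|\}$. We consider the varieties
\[
Z=g\Lambda_tX,\qquad \Omega_Z=\chi(g)^{-1}t^n(g\Lambda_t)_*\Omega,\qquad \mu_Z=t^{2n}(g\Lambda_t)_*\mu_X .
\]
Let $F_\alpha$ be a homogeneous basis of $I_\cC$ up to a degree that exceeds all $w_I$ and the degrees of a set of generators.

\begin{lem}\label{equations}
There are $b,d_1>0$ with the following property. If $t\le1$ and $t^b|g|^{d_1}\le\eta$, then on $Z$
\[
F_\alpha+P_\alpha=0,\qquad dz_I/\Omega_Z=J_I+Q_I.
\]
Here $P_\alpha$ and $Q_I$ are polynomials of degrees less than $\deg F_\alpha$ and $w_I-n$, with coefficients $O(\eta)$.
\end{lem}
\begin{proof}
For $g=1$, substitute $\Lambda_t^{-1}z$ in the lifts of the $F_\alpha$ and in \eqref{JI}. The lower order terms gain a factor $O(t^b)$.

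A general $g$ preserves degrees, and it acts on polynomials of bounded degree with norm bounded by a power of $|g|$. It preserves the span of the $F_\alpha$ of each degree. Recombining the equations gives the first identity. It transforms $(J_I)$ into a system that agrees with $(J_I)$ on $\cC$. The difference is a combination of the $F_\alpha$, which we replace by $-P_\alpha$.
\end{proof}

We say that $Z$ is \emph{$\eta$-close} if $t\le 1$ and $t^b|g|^{d_1}\le\eta$. We write $Z_i\to\cC$ if $Z_i$ is $\eta_i$-close with $\eta_i\to0$. In that case bounded sequences of points of $Z_i$ accumulate only on $\cC$.

Consider the family $\cZ=(g\Lambda_t\times{\rm id})\cX$. Its fibres are $Z^\tau=\Lambda'_\tau Z$, with the forms $\tau^{n'}(\Lambda'_\tau)_*\Omega_Z$, and its central fibre is $(\cC,\Omega_\cC)$. The identities of Lemma \ref{equations} persist on $Z^\tau$. The error terms are polynomial in $\tau$, and they are $O_M(\eta)$ for $|\tau|\le M$.

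Near a point of $\cC^\circ$, choose $N-n$ of the $F_\alpha$ with independent differentials. For small $\eta$, the corresponding equations cut out a connected graph over the product of a polydisc in $\bC^n$ with $\{|\tau|<M\}$. This graph contains an $(n+1)$-dimensional piece of $\cZ$, so it coincides with $\cZ$ there. Thus, over compact subsets of $\cC^\circ$, the pair $(Z,\Omega_Z)$ is a graph that is $O(\eta)$-close to $(\cC,\Omega_\cC)$ in every $C^k$ norm. Convergence of functions \emph{over $\cC^\circ$} will refer to these graphs.

\subsection{Uniform pluripotential estimates}

In this subsection $B$ is a fixed Euclidean ball about $0$, and $Z$ is either $\cC$ or $\eta$-close for a sufficiently small $\eta$. We write $\mu=\mu_Z$ and $|J|^2=\sum_I|dz_I/\Omega_Z|^2$. Then $\omega_0^n|_Z$ is a constant multiple of $|J|^2\mu$, and $|J|$ is uniformly bounded on $Z\cap B$. All constants are independent of $Z$.

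\begin{lem}\label{slice}
Let $K\subset U\subset\bC^N$, with $K$ compact and $U$ open. There is a compact set $K'\subset U\setminus\Sigma$ such that, for small $\eta$, every psh function $f$ on $Z\cap U$ satisfies $\sup_{Z\cap K}f\le\sup_{Z\cap K'}f$. The same holds on $Z^\tau$ for bounded $\tau$.
\end{lem}
\begin{proof}
For $x\in\cC\cap K$, take an affine subspace $P\ni x$ of codimension $n-1$ that meets $\Sigma$ in a finite set. Take a small ball $B'\Subset U$ about $x$ with $P\cap\partial B'\cap\Sigma=\emptyset$. Let $x'\in Z$ be near $x$, and let $P'$ be the parallel subspace through $x'$. Then $Z\cap P'$ has positive dimension at $x'$, and $P'\cap\partial B'$ stays a fixed distance from $\Sigma$. Apply the maximum principle on $Z\cap P'\cap B'$, and cover $\cC\cap K$ by finitely many neighbourhoods of such points $x$.
\end{proof}

\begin{lem}\label{integrable}
There are $a,C>0$ such that $\int_{Z\cap B}|J|^{-2a}d\mu\le C$. Moreover, $\mu(Z\cap B\cap U)$ tends to $0$ uniformly in $Z$ as the neighbourhood $U$ shrinks to $\Sigma$.
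\end{lem}
\begin{proof}
Choose balls $B\Subset B'\Subset B''$ with $\Lambda'_\tau B\subset B'$ for $|\tau|\le2$. Since $\cC$ is klt, the integral over $\cC\cap B''$ is finite for some $a>0$.

From $\cZ\cap(B''\times\{|\tau|<M\})$ remove the zero set of a polynomial that vanishes on $\Sigma$ but not on $\cC$. The result is a Stein manifold. Apply the Ohsawa--Takegoshi theorem \cite{OT} on it, with the weight $a\log|J|^2$. We obtain a holomorphic function $F$, equal to $1$ on $\cC$, with
\[
\int_{|\tau|<M}\int_{Z^\tau\cap B''}|F|^2|J|^{-2a}\,d\mu_{Z^\tau}\,dA(\tau)\le C_0M^2 .
\]
Here $C_0$ is independent of $M$ and $Z$. Being square integrable, $F$ extends holomorphically to the smooth locus of $\cZ$ in this region.

Let $K'$ be given by Lemma \ref{slice} for $\overline{B'}\subset B''$. On the graphs over $K'$, the mean value inequality bounds $F$ for $|\tau|\le M/2$, independently of $M$. The Schwarz lemma in $\tau$ then gives $|F-1|\le C|\tau|/M$ there. Fix $M$ large and then $\eta$ small. By Lemma \ref{slice}, $|F-1|\le1/2$ on $Z^\tau\cap B'$ for $1\le|\tau|\le2$. For these $\tau$, the change of variables $\Lambda'_\tau$ bounds $\int_{Z\cap B}|J|^{-2a}d\mu$ by a constant times the integral over $Z^\tau\cap B'$. This proves the first claim.

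Let $p_I:\bC^N\to\bC^n$ be the coordinate projections. A fibre of $p_I|_Z$ has a uniformly bounded number of isolated points, by B\'ezout's theorem. Hence
\[
\mu(Z\cap B\cap U)\le C\delta^{2a}+C\delta^{-2}\sum_I{\rm vol}\,p_I(B\cap U)
\]
for every $\delta>0$. Since $p_I(\Sigma)$ has measure zero, the second claim follows.
\end{proof}

\begin{lem}\label{ABP}
\begin{enumerate}[(1)]
\item For $0\le H\in L^2(Z\cap B,\mu)$ there is a continuous psh function $\psi$ on $B$ such that $-C\|H\|_{L^2}^{1/n}\le\psi\le0$ and $\MA(\psi)\ge H\mu$ on the smooth part of $Z\cap B$.
\item Let $U\subset Z\cap B$ be open, with $U\subset\cC^\circ$ if $Z=\cC$. Let $\omega$ be a K\"ahler form on $U$, and let $w$ be smooth and bounded above on $U$. Assume that $\limsup w\le0$ at every boundary point of $U$, except at points of $\Sigma$ when $Z=\cC$. Assume also that $\omega^n\le M\mu$ and $\Delta_\omega w\ge-A$ on $S=\{w>0\}$. Then
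\[
w\le CAM^{1/n}\mu(S)^{1/2n}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Partition the smooth part of $Z\cap B$ into Borel sets $S_I$ on which $|dz_I/\Omega_Z|$ is the largest of the components. Write $(p_I)_*(1_{S_I}H\mu)=f_I\,dV$. By the bound on the fibres, H\"older's inequality and Lemma \ref{integrable}, for $q>1$ close to $1$ we have
\[
\int f_I^q\,dV\le C\int H^q|J|^{-2(q-1)}d\mu\le C\|H\|_{L^2}^q .
\]
By Ko\l odziej's theorem \cite{Kol}, the equation $\MA(\psi_I)=f_IdV$ has a continuous solution with zero boundary values on a ball containing $p_I(B)$, and $|\psi_I|\le C\|f_I\|_{L^q}^{1/n}$. Take $\psi=\sum_I\psi_I\circ p_I$.

(2) Take $H=1_S$. The mixed Monge--Amp\`ere inequality \cite{Din} gives $\Delta_\omega\psi\ge nM^{-1/n}$ on $S$. Let $\sigma=\log\sum|q_l|^2\le0$, where the polynomials $q_l$ cut out $\Sigma$. If $Z\ne\cC$, put $\sigma=0$ instead. The function $w+AM^{1/n}\psi/n+\eps\sigma$ is subharmonic on $S$ and nonpositive at its boundary. Apply the maximum principle and let $\eps\to0$.
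\end{proof}

A psh function on $\cC$ extends to a psh function on $\bC^N$ (\cite[Theorem A]{CGZ}). By mollifying, it is the decreasing limit of restrictions of smooth strictly psh functions on $\bC^N$. If it is continuous, the convergence is locally uniform on $\cC$, by Dini's theorem.

This also shows that \emph{$\vphi$ is continuous}. Let $\Phi_l$ be such approximations of the psh function that equals $\vphi$ where $\vphi\le1$ and $1+\log\vphi$ elsewhere. On a large sphere we have $\Phi_l<\vphi$ for large $l$. Apply Lemma \ref{ABP}(2) with $\omega=\omega_\cC$ and $w=\Phi_l-\vphi-\eps$. It gives $\Phi_l\le\vphi+\eps+o(1)$ on $\cC^\circ$, and hence on $\cC$ by upper semicontinuity. So $\Phi_l\to\vphi$ uniformly near the vertex, and homogeneity does the rest.

From now on we extend $\vphi$ to a continuous function on $\bC^N$ that is positive away from $0$ and satisfies $\vphi\circ\Lambda_t=t^2\vphi$. We put $B_s=\{\vphi<s^2\}\subset\bC^N$.

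\begin{lem}\label{transfer}
Let $Z_i\to\cC$, and let $U\subset\bC^N$ be bounded and open. Let $v_i$ be smooth strictly psh functions on $Z_i\cap U$ that converge to $v$ locally uniformly over $\cC^\circ\cap U$.
\begin{enumerate}[(1)]
\item If $G$ is continuous on $U$ and $v\le G$, then $v_i\le G+o(1)$ on compact subsets of $U$.
\item Let $G$ be continuous on $\bC^N$ and psh on $\cC$, with $v\ge G$. Assume that $v_i\ge G-o(1)$ outside a fixed compact subset of $U$, and that $\MA(v_i)\le M\mu_{Z_i}$ on $\{v_i<G\}$. Then $v_i\ge G-o(1)$ on $Z_i\cap U$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), apply Lemma \ref{slice} in balls on which $G$ has small oscillation.

For (2), choose a smooth psh function $\Phi$ on $\bC^N$ with $|\Phi-G|<\eps$ on $Z_i\cap U$ for large $i$. Put $w=\Phi-v_i-3\eps$. For large $i$, the set $\{w>0\}$ avoids the boundary of $U$ and any given compact set disjoint from $\Sigma$. Its measure therefore tends to $0$, by Lemma \ref{integrable}. Since $\Delta_{dd^cv_i}w\ge-n$, Lemma \ref{ABP}(2) gives $w\le o(1)$.
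\end{proof}

\subsection{Gradient estimates}

We use the estimate of Cheng--Yau \cite{CY75}: a positive harmonic function $f$ on a relatively compact unit geodesic ball satisfies $|\nabla f|\le Cf$ at the centre. The constant depends only on the dimension and a lower Ricci bound. In particular, bounded holomorphic functions have bounded gradient.

Suppose that $\omega=dd^cv$, that $\Ric\ge-(n+1)\omega$, and that $v>-1$ on such a ball. For a dimensional constant $c$, the function $v+1+c(1-s^2)$ is positive and harmonic on the product of the ball with $(-1,1)$. So at the centre
\begin{equation}\label{grad}
|\nabla v|\le C_n(v+2).
\end{equation}
Fix $c_0=1/(10C_n)$. The next lemma follows at once: along the paths in question, $v$ changes by at least $0.85$ while $|\nabla v|\le7C_n$.

\begin{lem}\label{length}
Let $\omega=dd^cv$ be a K\"ahler metric with $\Ric\ge-\omega$ on an open set $W$, where $Z\cap B_2\subset W\subset Z$. Assume that $v>-1$ on $W$ and that $|v-\vphi|\le1/5$ on $Z\cap B_2$. Assume also that the unit geodesic balls centred in $Z\cap B_2$ are relatively compact in $W$. Then
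\begin{equation}\label{L}
\text{every path in $Z\cap B_2$ from $B_1$ to the complement of $\overline{B_{3/2}}$ has length at least $c_0$.}
\end{equation}
\end{lem}

We also use interior regularity in the following standard form. Let $\MA(v)=e^{\lambda v+P}\mu$ in a coordinate ball, with $\lambda$ a constant and $P$ pluriharmonic. Then bounds on $\lambda$, $v$ and $P$, together with $dd^cv\ge c\,\omega_0$, give interior bounds on all derivatives of $v$. Indeed, the equation bounds $dd^cv$ from above, and one applies \cite{Wang} and Schauder theory.

\section{Twists of the cone potential}

\subsection{Harmonic functions of growth at most two}

Let $\cH$ be the space of bounded real harmonic functions on $\cC^\circ\cap B_1$, with the supremum norm.

\begin{prop}\label{linear}
There are $\alpha\in(0,1]$ and a bounded projection $\pi$ of $\cH$ onto a finite dimensional space $E=E_0\oplus E_1$ such that
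\[
|h-\pi h|\le C\|h\|\,\vphi^{1+\alpha}\qquad(h\in\cH).
\]
The space $E_0$ is spanned by real parts of homogeneous polynomials of degree at most $2$. Every $h\in E_1$ is homogeneous of degree $2$. For $h\in E_1$ there is an endomorphism $A_h$ of $\bC^N$, linear in $h$, such that $e^{A_h}\in\bG$ and $\frac{d}{ds}\big|_{s=0}\vphi\circ e^{sA_h}=h$ on $\cC^\circ$.
\end{prop}
\begin{proof}
\emph{Compactness.} We claim that $Th=h\circ\Lambda_{1/2}$ is a compact operator on $\cH$. By interior estimates, it suffices to consider $h_i$ with $|h_i|\le1$ that tend to $0$ locally uniformly on $\cC^\circ\cap B_1$. Apply Lemma \ref{ABP}(2) to $\pm h_i-\eps-\vphi^l$. It gives $\sup_{B_{1/2}}|h_i|\le\eps+4^{-l}+o(1)$, which proves the claim.

Let $\pi$ be the Riesz projection for the eigenvalues of $T$ of modulus at least $1/4$, and let $E$ be its image. On $\ker\pi$ the spectral radius of $T$ is less than $1/4$. This gives the asserted decay. The space $E_\bC$ is finite dimensional and invariant under the dilations and the Reeb flow, hence under $\fe$ and $\bar\fe$. Since $T$ is invertible on $E_\bC$, its elements extend to harmonic functions on $\cC^\circ$ that are bounded by polynomials in $\vphi$.

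\emph{Bidegrees.} Put $\nu=e^{-\vphi}\mu_\cC$. The $\bar\partial$-Laplacian for $\nu$ is $-\Delta_{\omega_\cC}+\bar\fe$, and it acts on $E_\bC$ as $\bar\fe$. Since $\omega_\cC$ has a locally bounded potential, the analytic set $\Sigma$ has zero capacity. That is, there are cut-off functions vanishing near $\Sigma$ and tending to $1$ whose Dirichlet integrals tend to $0$ locally. Integrate by parts with these and with radial cut-offs. Taking first $h'=h$, we get $\bar\partial h\in L^2(\nu)$, and then
\begin{equation}\label{parts}
\langle\bar\fe h,h'\rangle_\nu=\langle\bar\partial h,\bar\partial h'\rangle_\nu
\end{equation}
for $h\in E_\bC$, with $h'$ in $E_\bC$ or a holomorphic polynomial.

So $\bar\fe$ is symmetric and nonnegative on $E_\bC$, and by conjugation so is $\fe$. Hence $E_\bC$ has a basis of functions with $\fe h=ph$ and $\bar\fe h=qh$, where $p,q\ge0$ and $p+q\le2$. If $q=0$, then $h$ is holomorphic by \eqref{parts}. It is then a homogeneous polynomial, since $\cC$ is normal.

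Suppose that $q>0$. The projection of $h$ to the holomorphic functions in $L^2(\nu)$ is an eigenfunction of the Reeb flow, hence a polynomial. It vanishes by \eqref{parts}. The manifold $\cC^\circ$ has a complete K\"ahler metric, so the H\"ormander--Demailly estimate \cite{Dem} applies. It gives
\[
\|h\|_\nu^2\le\|\bar\partial h\|_\nu^2=q\|h\|_\nu^2 ,
\]
so $q\ge1$. In the same way $p=0$ or $p\ge1$. Thus every basis element is holomorphic, antiholomorphic, or has $p=q=1$. The first two types give $E_0$, and the third gives $E_1$.

\emph{The case $p=q=1$.} Let $h\in E_1$, and let $W$ be its $(1,0)$-gradient. For a real $\beta\in C_c^\infty(\cC^\circ)$, apply the same estimate with the weight $\vphi_s=\vphi+s\beta$, for small $s\in\bR$. The projection of $h$ to the holomorphic functions for this weight has norm $O(s)$. Hence
\[
\int|h|^2e^{-\vphi_s}d\mu_\cC-O(s^2)\le\int|\bar\partial h|^2_{dd^c\vphi_s}e^{-\vphi_s}d\mu_\cC ,
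\]
with equality at $s=0$. Comparing derivatives at $s=0$ gives
\[
\int\beta_{i\bar j}W^i\overline{W^j}\,d\nu=\int\beta\,(|h|^2-|W|^2)\,d\nu .
\]
On the other hand, the divergence of $W$ with respect to $\nu$ is $\Delta h-\bar\fe h=-h$. Two integrations by parts, in coordinates where $\mu_\cC$ is Lebesgue measure, therefore give
\[
\int\beta_{i\bar j}W^i\overline{W^j}\,d\nu=\int\beta\,(|h|^2-|W|^2+|\bar\partial W|^2)\,d\nu .
\]
As $\beta$ is arbitrary, $W$ is holomorphic.

By normality $W$ extends to $\cC$. It commutes with $\fe$, so it preserves each $R_d$. By our choice of coordinates it is therefore induced by an endomorphism of $\bC^N$ that commutes with all $\Lambda_t$. Let $A_h$ generate the flow of $\re W$. This flow preserves $\mu_\cC$ because $\Delta h=0$. Finally $(\re W)\vphi=\frac12(\fe h+\bar\fe h)=h$.
\end{proof}

For $h\in E_1$ we have $|h|\le\|h\|\vphi$. So, when $\|h\|\le1$,
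\begin{equation}\label{flow}
|\vphi\circ e^{A_h}-\vphi|\le C\|h\|\vphi\ \text{ on }\cC,\qquad \vphi\circ e^{A_h}-\vphi=h+O(\|h\|^2)\ \text{ locally on }\cC^\circ .
\end{equation}
We fix a linear choice of polynomials $f$ on $\bC^N$ representing the elements of $E_0$, and write elements of $E$ as $\re f+h$.

Choose points $y_1,\dots,y_m\in\cC^\circ\cap B_1$ such that evaluation at them is an isomorphism $E\to\bR^m$. Let $0<\theta<1/10$. For a function $w$, let $\Pi w\in E$ be the element that agrees with $w$ at the points $\Lambda_\theta y_l$. The space $E$ is spanned by homogeneous functions of degrees in $[0,2]$. So for $h\in\cH$ and $\theta\le s\le1$,
\[
\sup_{B_s}|\Pi(h-\pi h)|\le C\|h\|\theta^{2+2\alpha}(s/\theta)^2 .
\]
Hence there is a constant $K_1$, \emph{independent of $\theta$}, such that
\begin{equation}\label{Pi}
\|\Pi h\|\le K_1\|h\|,\qquad |h-\Pi h|\le K_1\|h\|(\vphi+\theta^2)^{1+\alpha}\qquad(h\in\cH).
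\end{equation}

For a function on a variety $Z$ close to $\cC$, we define $\Pi$ in the same way. We use its values at the points where $Z$ meets fixed small normal discs through the points $\Lambda_\theta y_l$. These points depend continuously on $(g,t)$.

\subsection{Decay on the cone}

\begin{lem}\label{decaycone}
There is a constant $K$ with the following property. For all $\theta$ and $c_1>0$ there is $\eps>0$ such that the following holds. Let $v$ be smooth on $\cC^\circ\cap B_1$, with
\[
\MA(v)=\mu_\cC,\qquad dd^cv\ge c_1\omega_0,\qquad |v-\vphi|\le e,\qquad 0<e\le\eps .
\]
Write $\Pi(v-\vphi)=\re f+h$, and put
\[
\bar v=\re f+\vphi\circ e^{A_h},\qquad \rho=K(\vphi\circ e^{A_h}+\theta^2)^{1+\alpha}.
\]
Then $e+|\bar v-\vphi|\le e\rho$ on $\cC\cap\{1/2\le\vphi\le1\}$, and $|v-\bar v|\le2e\rho$ on $\cC^\circ\cap B_1$.
\end{lem}
\begin{proof}
It suffices to prove this along a subsequence of any sequence $v_i$ with $e_i\to0$. By interior regularity, $v_i\to\vphi$ smoothly on $\cC^\circ\cap B_1$. The functions $(v_i-\vphi)/e_i$ solve linear elliptic equations whose coefficients converge to those of $\Delta_{\omega_\cC}$. So along a subsequence they converge to some $h_\infty\in\cH$ with $\|h_\infty\|\le1$.

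By \eqref{flow} and \eqref{Pi}, $(\bar v_i-\vphi)/e_i\to\Pi h_\infty$ on $\cC^\circ$. Moreover $|\bar v_i-\vphi|\le K_2e_i$ on $\cC\cap B_1$ for large $i$, where $K_2$ is independent of $\theta$. Take $K$ large in terms of $K_1$ and $K_2$. Then the first assertion holds. By \eqref{Pi}, we also have $|v_i-\bar v_i|<e_i\rho_i$ on any given compact subset of $\cC^\circ\cap B_1$, for large $i$. So the measure of $\{|v_i-\bar v_i|>e_i\rho_i\}$ tends to $0$.

The form $\bar\omega_i=dd^c\bar v_i$ is a cone metric with $\bar\omega_i^n=\mu_\cC$, and $0\le dd^c\rho_i\le CK\bar\omega_i$ on $B_1$. The inequality between the arithmetic and geometric means gives
\[
\Delta_{\bar\omega_i}(v_i-\bar v_i-e_i\rho_i)\ge-CKe_i,\qquad
\Delta_{dd^cv_i}(\bar v_i-e_i\rho_i-v_i)\ge-CKe_i .
\]
By Lemma \ref{ABP}(2), $|v_i-\bar v_i|\le e_i\rho_i+o(e_i)$. Since $\rho_i\ge K\theta^{2+2\alpha}$, the lemma follows.
\end{proof}

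\subsection{Decay on nearby varieties}

\begin{defn}
A pair $(Z,v)$ is $\eta$-admissible if $Z$ is $\eta$-close, $v$ is smooth and strictly psh on $Z\cap B_2$, the metric $dd^cv$ satisfies \eqref{L}, and
\begin{equation}\label{eqn}
\MA(v)=e^{\gamma}\mu_Z,\qquad|\gamma|\le\eta,\qquad dd^c\gamma=\lambda\,dd^cv\ \text{ for a constant }\lambda\in[0,1].
\end{equation}
Its excess is $e(Z,v)=\sup_{Z\cap B_2}|v-\vphi|$.
\end{defn}

For an admissible pair we have $\Ric=-\lambda\,dd^cv$. By \eqref{L}, geodesic balls of radius $c_0$ centred in $Z\cap B_1$ are relatively compact in $Z\cap B_2$. The gradient estimate for the coordinate functions therefore gives a uniform constant $c_1>0$ with
\begin{equation}\label{lower}
dd^cv\ge c_1\omega_0\quad\text{on }Z\cap B_1 .
\end{equation}

Fix $\theta<\min\{1/10,c_0/2\}$ such that $2K(5\theta^2)^{1+\alpha}\le\theta^2/2$. Given $(Z,v)$, write $\Pi(v-\vphi)=\re f+h$ and define
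\begin{equation}\label{step}
Z'=\Lambda_\theta^{-1}e^{A_h}Z,\qquad v'=\theta^{-2}(v-\re f)\circ e^{-A_h}\Lambda_\theta .
\end{equation}
Note that $\|\re f\|+\|h\|\le C_\theta\,e(Z,v)$.

\begin{prop}\label{decay}
There is $\eps_0>0$ such that for every $\delta>0$ there is $\eta>0$ with the following property. If $(Z,v)$ is $\eta$-admissible and $e(Z,v)\le\eps_0$, then $(Z',v')$ satisfies \eqref{L} and \eqref{eqn}, and
\[
e(Z',v')\le\tfrac12e(Z,v)+\delta .
\]
\end{prop}
\begin{proof}
Take $\eps_0\le\theta^2/10$, smaller than the number $\eps$ of Lemma \ref{decaycone}, and so small that $\vphi\circ e^{\pm A_h}$ is within a factor $1.01$ of $\vphi$. Condition \eqref{eqn} holds with the same $\gamma$ and with $\theta^2\lambda$ in place of $\lambda$. For \eqref{L}, apply Lemma \ref{length} to the potential $\theta^{-2}v\circ e^{-A_h}\Lambda_\theta$ of $dd^cv'$, with $W$ the image of $Z\cap B_2$. The unit balls in that lemma are relatively compact because $\theta<c_0$.

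Suppose that the estimate fails for $\eta_i$-admissible pairs $(Z_i,v_i)$ with $\eta_i\to0$. We may assume that $e(Z_i,v_i)\to e$. Then $e>0$, since $e(Z',v')\to0$ when $e(Z,v)\to0$. By \eqref{lower} and interior regularity, a subsequence of $v_i$ converges smoothly over $\cC^\circ\cap B_1$. The limit $v$ satisfies the hypotheses of Lemma \ref{decaycone}, and $(f_i,h_i)\to(f,h)$. That lemma gives
\[
\bar v-2e\rho\le v\le\bar v+2e\rho .
\]

Here $\bar v-2e\rho=\re f+F(\vphi\circ e^{A_h})$, where $F(x)=x-2eK(x+\theta^2)^{1+\alpha}$. If $\eps_0$ is small, $F(e^s)$ is convex and increasing for $e^s\le4$. Continuing it linearly in $s$ makes the lower barrier psh on all of $\cC$. By the first assertion of Lemma \ref{decaycone}, $v_i\ge\bar v-2e\rho-o(1)$ on $Z_i\cap\{1/2\le\vphi<1\}$. So Lemma \ref{transfer} applies and gives
\[
|v_i-\bar v|\le2e\rho+o(1)\quad\text{on }Z_i\cap B_{1/2}.
\]
Where $\vphi\circ e^{A_h}\le4\theta^2$, we have $2e\rho\le\theta^2e/2$ by the choice of $\theta$. Hence $e(Z_i',v_i')\le e/2+o(1)$, a contradiction.
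\end{proof}

\section{Proof of Theorem \ref{main} and its corollaries}

\subsection{Step 1: K\"ahler--Einstein metrics on large domains}

\begin{lem}\label{outer}
There is a constant $C$ with the following property. For every small $\tau>0$ there are $\eta>0$ and a smooth strictly psh function $\Phi$ on $\bC^N$ such that the following holds for every $\eta$-close $Z$. On $D_Z=Z\cap B_3\cap\{\Phi<1\}$ there is a unique smooth function $v$ for which $dd^cv$ is a complete K\"ahler metric and
\[
\MA(v)=e^{(n+1)v}\mu_Z .
\]
It depends continuously on $(g,t)$ in the locally uniform topology. Moreover $dd^cv\ge C^{-1}\omega_0$ on $D_Z$, and
\[
|v+\log(1-\vphi)|\le C\tau\quad\text{on }Z\cap B_{1/2}.
\]
\end{lem}
\begin{proof}
Choose $\Phi$ with $|\Phi-\vphi|<\tau/2$ on $\cC\cap\overline{B_3}$. For small $\eta$ we have $D_Z\Subset B_2$.

\emph{Uniform estimates.} Let $s\le1$ be a regular value of $\Phi|_Z$ close to $1$. By Cheng--Yau \cite{CY80}, the equation has a complete solution $v$ on $Z\cap B_3\cap\{\Phi<s\}$ with $v+\log(s-\Phi)$ bounded. We record four estimates that are uniform in $Z$ and $s$.

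(a) We have $dd^cv\ge C^{-1}\omega_0$, by the gradient estimate for the coordinate functions. This constant does not depend on $\Phi$.

(b) On compact subsets of a coordinate ball $\{|x|<r\}$ in the domain, $v$ is bounded above in terms of $r$ and a lower bound for the density of $\mu_Z$. This follows by comparison with $-\log(r^2-|x|^2)+C$.

(c) We have $v\ge-\kappa\log(1-\Phi)-C$ for some $\kappa>0$. Here and in (d), $C$ may depend on $\Phi$. To see this, take $\psi$ from Lemma \ref{ABP}(1) with $H=|J|^{-a}$, and define $\kappa$ by $(n+1)\kappa=na/(2+a)$. For $1<s'<2$,
\[
\MA\big(\psi-\kappa\log(s'-\Phi)\big)\ge\big(c(s'-\Phi)^{-n}|J|^2+|J|^{-a}\big)\mu_Z\ge c'(s'-\Phi)^{-(n+1)\kappa}\mu_Z .
\]
So $\psi-\kappa\log(s'-\Phi)-C$ is a bounded subsolution. It lies below $v$ by the comparison principle. Now let $s'\to1$.

(d) We have $|\nabla v|\le C(v+C)$, by \eqref{grad} and the lower bound in (c).

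\emph{Existence and continuity.} Let $s\to1$. By (a)--(c), a subsequence converges smoothly to a solution on $D_Z$ that still satisfies (a)--(d). It is complete by (c) and (d). The complete solution is unique, by Yau's Schwarz lemma for volume forms \cite{Yau}. The same compactness and uniqueness argument, applied to a convergent sequence of parameters $(g,t)$, proves continuity.

\emph{Comparison with the cone.} Let $Z_i\to\cC$. A subsequence of the solutions $v_i$ converges smoothly over $\cC^\circ\cap B_3\cap\{\Phi<1\}$ to a solution $v$. By Lemma \ref{slice}, $v$ is locally bounded above near $\Sigma$. By (c), it is bounded below and tends to $+\infty$ as $\Phi\to1$.

The function $v^s=-\log(s-\vphi)+\frac{\log s}{n+1}$ solves the same equation on $\cC^\circ\cap\{\vphi<s\}$. With $\sigma$ as in the proof of Lemma \ref{ABP}, the functions
\[
v^{1+\tau}+\eps\sigma-v\quad\text{and}\quad v+\eps\sigma-v^{1-\tau}
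\]
attain their maxima at interior points of their domains in $\cC^\circ$. The equation shows that both maxima are nonpositive. Hence $v^{1+\tau}\le v$, and $v\le v^{1-\tau}$ on $\{\vphi<1-\tau\}$.

Lemma \ref{transfer} carries these bounds over to $v_i$ on $Z_i\cap B_{1/2}$, up to $o(1)$. For the lower bound, continue $v^{1+\tau}$ linearly in $\log\vphi$ beyond $\vphi=1+3\tau/4$; the required inequality near the boundary then follows from (c). On $B_{1/2}$, both $v^{1\pm\tau}$ are within $C\tau$ of $-\log(1-\vphi)$. The last estimate follows.
\end{proof}

\subsection{Step 2: Choice of the twists}

Choose $\eps_1>0$ so small that every $h$ in the ball $\mathfrak B=\{h\in E_1:\|h\|\le\eps_1\}$ satisfies
\[
\theta^b|e^{A_h}|^{d_1}\le\theta^{b/2},\qquad e^{-A_h}\Lambda_\theta B_1\subset B_{2\theta}.
\]
Decrease $\eps_0$ so that $C_\theta\eps_0<\eps_1$. Let $\eta$ be given by Proposition \ref{decay} for $\delta=\eps_0/2$. We will choose a small $r>0$, then apply Lemma \ref{outer} with $\tau=r^4$, and finally choose a small $t>0$. None of these choices depends on the integer $k$ below.

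Fix $k\ge1$ and $(h_1,\dots,h_k)\in\mathfrak B^k$. Put
\begin{equation}\label{frames}
Z_0=\Lambda_tX,\qquad Z_j=e^{-A_{h_j}}\Lambda_\theta Z_{j-1}=g_j\Lambda_{t\theta^j}X\qquad(1\le j\le k).
\end{equation}
By the choice of $\eps_1$, $Z_j$ is $t^b\theta^{bj/2}$-close, \emph{whatever the $h_j$ are}. Fix $x_0\in X$. For small $t$, all the $Z_j$ and $\Lambda_rZ_k$ are as close to $\cC$ as we need, and the image of $x_0$ in each $Z_j$ lies in $B_1$.

Let $v$ be the function of Lemma \ref{outer} on $\Lambda_rZ_k$, and let $v(x_0)$ be its value at the image of $x_0$. On $Z_k$ define
\[
v_k=r^{-2}e^{-(n+1)v(x_0)/n}\,v\circ\Lambda_r,\qquad\gamma=(n+1)\big(v\circ\Lambda_r-v(x_0)\big).
\]
Then $\MA(v_k)=e^\gamma\mu_{Z_k}$, and $dd^c\gamma=\lambda\,dd^cv_k$ with $0<\lambda\le Cr^2$. Since $|v-\vphi|\le Cr^4$ on $B_{2r}$, we have $|\gamma|\le Cr^2$ and $|v_k-\vphi|\le Cr^2$ on $Z_k\cap B_2$.

Lemma \ref{length} applies with $W=Z_k\cap B_{1/(2r)}$. Indeed $v_k\ge-Cr^2$ on $W$, and the unit balls are relatively compact in $W$ because $dd^cv\ge C^{-1}\omega_0$. So for small $r$ the pair $(Z_k,v_k)$ is $\eta$-admissible with excess at most $\eps_0$.

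For $j=k,k-1,\dots,1$, define $f_j$, $h_j'$ and $v_{j-1}$ recursively by
\[
\Pi(v_j-\vphi)=\re f_j+h_j',\qquad v_{j-1}=\theta^{-2}(v_j-\re f_j)\circ e^{-A_{h_j}}\Lambda_\theta .
\]
The second formula uses the given $h_j$, not $h'_j$, so $v_{j-1}$ is a function on $Z_{j-1}\cap B_2$. By Lemma \ref{outer}, each $h_j'$ depends continuously on $(h_1,\dots,h_k)$. Let ${\rm ret}:E_1\to\mathfrak B$ be the radial retraction. By Brouwer's theorem, we can choose $(h_1,\dots,h_k)$ such that
\[
h_j={\rm ret}(h_j')\qquad\text{for all }j.
\]

For this choice we claim that \emph{every $(Z_j,v_j)$ is $\eta$-admissible with excess at most $\eps_0$}. This holds for $j=k$. Suppose it holds for some $j\ge1$. Then $\|h'_j\|\le C_\theta\eps_0<\eps_1$, so $h_j=h'_j$. Thus $(Z_{j-1},v_{j-1})$ is exactly the pair \eqref{step} obtained from $(Z_j,v_j)$. By Proposition \ref{decay}, it satisfies \eqref{L} and \eqref{eqn} and has excess at most $\eps_0$. We already know that $Z_{j-1}$ is $\eta$-close. The claim follows by downward induction.

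\subsection{Step 3: Passage to the limit}

Let $k\to\infty$. The $h_j$ and $f_j$ are bounded, so along a diagonal subsequence they converge for each $j$. The preimages in $X$ of the sets $Z_j\cap B_1$ exhaust $X$, uniformly in the parameters.

Regard all the $v_j$ as functions on the same large domain of $X$. Then $v_0$ differs from $\theta^{-2j}v_j$ by the real part of a polynomial whose coefficients are bounded in terms of $j$. By the excess bound, \eqref{lower} and interior regularity, a further subsequence of $t^{-2}v_0$ converges smoothly on compact subsets of $X$. Call the limit $u$. It is strictly psh.

The limit of $\gamma$ is bounded and vanishes at $x_0$. It is pluriharmonic, because the constant $\lambda$ at level $0$ is at most $\theta^{2k}$. A bounded psh function on an affine variety is constant, so this limit is $0$. Hence $\MA(u)=\mu_X$.

Put $\omega=dd^cu$. In the limit we have pairs $(Z_j,v_j)$ for all $j\ge0$, with
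\[
\omega_j:=dd^cv_j=(t\theta^j)^2\omega .
\]
They satisfy \eqref{L}, and \eqref{eqn} with $\gamma=0$. Their excesses $e_j$ are at most $\eps_0$, and consecutive pairs are related by \eqref{step}. By \eqref{L}, the $\omega$-distance from $x_0$ to the complement of $Z_j\cap B_2$ is at least $c_0t^{-1}\theta^{-j}$. So $\omega$ is complete.

\subsection{Step 4: Geometry at infinity}

Since $Z_j\to\cC$, Proposition \ref{decay} gives $e_{j-1}\le e_j/2+o(1)$. As the $e_j$ are bounded, $e_j\to0$. Hence $h_j\to0$, $f_j\to0$ and $|g_j|=e^{o(j)}$. Applying the estimates at level $j+l$ for each fixed $l$, we obtain the following.
\begin{enumerate}[(i)]
\item $\omega_j\to\omega_\cC$ smoothly over $\cC^\circ$.
\item For each $\rho$, the $\omega_j$-ball of radius $\rho$ about $x_0$ lies in a bounded subset of $\bC^N$ independent of $j$. The coordinate functions are uniformly Lipschitz on it.
\end{enumerate}

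Fix $y\in\cC^\circ$, and let $x_j\in X$ correspond to the point of $Z_j$ over $y$. In $Z_j$, the image of $x_{j-1}$ tends to $\Lambda_\theta y$. Since $\cC^\circ$ is connected, (i) gives $d_\omega(x_{j-1},x_j)\le C\theta^{-j}$, and so $d_\omega(x_0,x_j)\le C\theta^{-j}$. By (i) again, the ball of radius $\theta^{-j}$ about $x_j$ has volume at least $c\,\theta^{-2nj}$. So $\omega$ has Euclidean volume growth. This proves (1).

Up to scaling, every tangent cone at infinity is a pointed limit $\hat X$ of a subsequence of $(Z_j,\omega_j,x_0)$. By (ii), the coordinates converge to a locally Lipschitz map $z:\hat X\to\cC$. By (i), $z^{-1}(\cC^\circ)$ is isometric to $(\cC^\circ,\omega_\cC)$ as a Riemannian manifold. By Lemma \ref{integrable} and volume convergence, $z^{-1}(\Sigma)$ has measure zero.

By \cite{CC1}, the regular set of $\hat X$ is an open K\"ahler manifold on which the convergence is smooth, and its complement has Hausdorff codimension at least two. On the regular set $z$ is holomorphic, so $z^{-1}(\Sigma)$ meets it in a nowhere dense analytic subset. Thus $z^{-1}(\Sigma)$ is a closed set of $(2n-1)$-dimensional Hausdorff measure zero. By \cite[Section 3]{CC2}, removing such a set does not change the length metric. This proves (2).

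Finally, represent $f$ by a polynomial of degree $d=\deg f$, whose top part $P$ does not vanish on $\cC$. On bounded subsets of $Z_j$,
\[
(t\theta^j)^df=P\circ g_j^{-1}+O(e^{-cj})\qquad\text{for some }c>0 .
\]
The class of $P\circ g_j^{-1}$ in $R_d$ has norm between $e^{-o(j)}$ and $e^{o(j)}$. Near $y$, the graph $Z_j$ is exponentially close to $\cC$. Together with (ii), this shows that the supremum of $|f|$ on the $\omega$-ball of radius $C\theta^{-j}$ about $x_0$ is $\theta^{-jd}e^{o(j)}$. This proves (3) and completes the proof of Theorem \ref{main}.\qed

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{corTY}]
The variety $X=\bar X\setminus D$ is affine with trivial canonical bundle, and the order of the pole along $D$ is a degree function on it. By inversion of adjunction $\bar X$ is klt. So Kawamata--Viehweg vanishing gives $H^1(\bar X,mD)=0$ for $m\ge-1$. Hence the graded ring is $\bigoplus_mH^0(D,mD|_D)$, and $-K_D\sim(a-1)D|_D$. By \cite{Li22,LXZ}, $D$ has a K\"ahler--Einstein metric with bounded potential, smooth on the regular locus. The Calabi ansatz turns it into a cone potential as in Theorem \ref{cone}. Now apply Theorem \ref{main}.
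\end{proof}

\begin{proof}[Proof of Corollary \ref{corCn}]
Consider the hypersurfaces $\{f=1\}\subset\bC^m$ and $\{z=f\}\subset\bC^m\times\bC$, where $z$ has weight $1$. Both are smooth with trivial canonical bundle, and the second is isomorphic to $\bC^m$. In both equations the top part is $\pm f$. So the weights induce degree functions whose cones are $V$ and $V\times\bC$. If $\vphi_V$ is the cone potential of $V$, then $\vphi_V+|z|^2$ is, up to a constant factor, a cone potential on $V\times\bC$. Apply Theorem \ref{main}.
\end{proof}

\end{document}
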